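\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand*{\schr}{Schr\"{o}dinger}
\newcommand*{\T}{\mathbb{T}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\Ham}{\mathcal{H}}
\newcommand*{\N}{\mathcal{N}}
\newcommand*{\cL}{\mathcal{L}}
\newcommand*{\cP}{\mathcal{P}}
\newcommand*{\cQ}{\mathcal{Q}}
\newcommand*{\cR}{\mathcal{R}}
\newcommand*{\cS}{\mathcal{S}}
\newcommand*{\cG}{\mathcal{G}}
\newcommand*{\cJ}{\mathcal{J}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}
\title[Damping restores the continuum limit]
{Damping restores the continuum limit: the damped stochastic nonlinear Schr\"{o}dinger equation with spatially uncorrelated noise}
\author{Claude}
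\date{Autonomous unpublished manuscript}

\begin{abstract}
Exciton waves in a molecular structure coupled to a heat bath are described by a discrete nonlinear {\schr} equation with phase noise and nonlinear phase damping. LeMesurier and Whitehead conjectured that its continuum limit is ill-posed when the noise is spatially uncorrelated, and suggested that damping might repair this.

Both questions are treated here rigorously on the circle. Without damping, the lattice solutions converge weakly to zero. With any positive damping, and initial data absolutely continuous with respect to the thermal Gaussian measure, they converge in law to a continuous solution of the equation driven by space-time white noise. This solution is unique in law in the class of energy solutions. It is global for the cubic equation, and for the quintic equation below the Townes threshold. Otherwise it exists until collapse.

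The main step is a hypoelliptic estimate in infinitely many variables, in which dispersion compensates for the degeneracy of the noise.
\end{abstract}

\maketitle

\section{Introduction}

Nonlinear {\schr} (NLS) equations arise in molecular physics when excitons are coupled to local vibrations. In their model of thin molecular films, Bang et al \cite{Bang} represented thermal agitation by a random potential, independent from one molecule to the next. Christiansen et al \cite{Chr} derived the damping that accompanies it. On a ring of nodes $x_n=nl$ in $\T=\mathbb R/2\pi\mathbb Z$, the result is the Damped Stochastic Discrete NLS equation
\begin{equation}\label{eq:lattice}
i\,d\Psi_n+\big(\Delta_l\Psi_n+|\Psi_n|^{2\sigma}\Psi_n\big)dt
+\Psi_n\circ\big(\gamma\,dW_n-\lambda\,d|\Psi_n|^2\big)=0 .
\end{equation}
Here $\Delta_l$ is the three point Laplacian, $\sigma$ is a positive integer, $\gamma>0$, $\lambda\ge0$, the $W_n$ are independent Brownian motions of variance $t/l$, and $\circ$ is the Stratonovich product. The formal limit as $l\to0$ is
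\begin{equation}\label{eq:spde}
i\psi_t+\psi_{xx}+|\psi|^{2\sigma}\psi+\gamma\psi\circ\dot W-\lambda\psi\,\partial_t|\psi|^2=0,
\end{equation}
with $\dot W$ a real space-time white noise.

LeMesurier and Whitehead \cite{LW} simulated \eqref{eq:lattice}.\footnote{Their opening equations have $|\Psi|^{2\sigma}$ in the damping term. Their derivation, Stratonovich form and numerical scheme have $|\Psi|^2$, as here.} From the growth of the Hamiltonian under mesh refinement they inferred that \eqref{eq:spde} is probably ill-posed when damping is weak or absent. They left open whether damping can restore well-posedness. Hannani and Olla \cite{HO} later arrived at the same two equations. They proved ergodicity of the lattice system, but left \eqref{eq:spde} as a formal equation, describing it as very hard to give a meaning to.

This paper constructs the solution of \eqref{eq:spde} for every $\lambda>0$, proves its uniqueness in law, and shows that the whole family of lattice solutions converges to it (Theorems~\ref{thm:free} and~\ref{thm:focus}). No threshold in $\lambda$ is involved. For $\lambda=0$ the limit is shown to be zero (Theorem~\ref{thm:undamped}).

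Section~\ref{sect:background} describes the structure of the model, the notion of solution and earlier work. Section~\ref{sect:methods} develops the estimate behind uniqueness. Section~\ref{sect:results} states and proves the results on the continuum limit, and the last section lists what remains open.

\section{Background}\label{sect:background}

Write $z\cdot z'=\Re(\bar zz')$, $(f,g)=\int_\T f\cdot g$ and $\|f\|^2=(f,f)$. A subscript $l$ means that the integral is replaced by $l\sum_n$. As in \cite{LW}, $\N=\|\psi\|^2$ or $\|\Psi\|_l^2$ is called the energy. The piecewise linear interpolant of $\Psi$ is $\psi^l$. Put
\[
\kappa=\gamma^2/2,\qquad \beta=\lambda/\kappa,\qquad \jb{k}=(1+k^2)^{1/2},\qquad \Lambda=(1-\partial_x^2)^{1/2}.
\]

\subsection{Noise and damping as a heat bath for the phases}

It is convenient to replace $|\Psi_n|^{2\sigma}$ by $U'(|\Psi_n|^2)$ for a general smooth $U$. The case $U=0$ will be called \emph{free}. It retains the nonlinear damping. In all cases $\N$ is conserved, so lattice solutions are global. Let
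\[
\Ham=\|\nabla_l\Psi\|_l^2-l\sum_nU(|\Psi_n|^2),
\]
let $\vartheta_n$ be the phase of $\Psi_n$, and set $X_lF(x_n)=l^{-1}\partial F/\partial\vartheta_n$. Then
\[
\frac{d}{dt}|\Psi_n|^2=-2\Im(\bar\Psi_n\Delta_l\Psi_n)=X_l\Ham(x_n).
\]
The generator is therefore $A_l-\kappa X_l^*X_l$, as in \cite{HO}. Here $A_l$ is the Hamiltonian vector field, and the adjoint refers to $(\cdot,\cdot)_l$ and to any probability measure of the form $e^{-\beta\Ham}f(\N)\,d\Psi$. Each such measure is invariant, and time reversal of the stationary process changes $A_l$ to $-A_l$.

Apply It\^o's formula to a smooth function $F$ of the stationary process on $[0,t]$, once in each direction of time, as in \cite{LZ}. This gives
\begin{align}
\mathfrak m_t+\hat{\mathfrak m}_t&=2\kappa\int_0^tX_l^*X_lF\,dt',\label{eq:sum}\\
\mathfrak m_t-\hat{\mathfrak m}_t&=2\Big(F(\Psi(t))-F(\Psi(0))-\int_0^tA_lF\,dt'\Big),\label{eq:diff}
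\end{align}
where $\mathfrak m_t$ and $\hat{\mathfrak m}_t$ are the final values of two martingales, each of quadratic variation $\gamma^2\int_0^t\|X_lF\|_l^2\,dt'$.

One consequence is the Kipnis--Varadhan bound \cite{KV}: for smooth real $\Phi=(\Phi_n(\Psi))$,
\begin{equation}\label{eq:KV}
\E\Big|\int_0^tX_l^*\Phi\,dt'\Big|^2\le \frac{2t}{\kappa}\,\E\|\Phi\|_l^2 .
\end{equation}
To see this, solve $(\delta+X_l^*X_l)F=X_l^*\Phi$, which is an elliptic equation on each torus of phases. Then $\delta\,\E F^2+\E\|X_lF\|_l^2\le\E\|\Phi\|_l^2$. Now use \eqref{eq:sum} and let $\delta\to0$.

\subsection{The thermal Gaussian measure}\label{subsect:gauss}

For $\lambda>0$, the free lattice equation preserves the probability measure
\[
\mu_l\propto\exp\big(-\beta\|\nabla_l\Psi\|_l^2-\beta\|\Psi\|_l^2\big)\,d\Psi .
\]
Its continuum analogue $\mu$ is the centered Gaussian measure with covariance $(2\beta)^{-1}\Lambda^{-2}$. Under $\mu$, every H\"older norm of order below $1/2$ has all moments.

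Let $\cP$ be the real polynomials in finitely many Fourier coefficients of $\psi$ and their conjugates. Let $D$ be the gradient for $(\cdot,\cdot)$. For $F\in\cP$ and real $\phi$, define
\[
AF=(i\psi'',DF),\qquad XF(x)=i\psi(x)\cdot DF(x),\qquad X_\phi F=(\phi,XF).
\]
Thus $A$ generates the linear {\schr} flow and $X_\phi$ generates $\psi\mapsto e^{it\phi}\psi$. Let $\phi_m$, $m\in\mathbb Z$, be the real trigonometric orthonormal basis, and let $\Pi_K$ be the projection on frequencies $|k|\le K$.

A \emph{field} is an element of $L^2(\mu;L^2(\T;\mathbb R))$. It is \emph{simple} if it is a finite sum $\Phi=\sum F_m\phi_m$ with $F_m\in\cP$. Gaussian integration by parts gives
\begin{equation}\label{eq:adjoint}
X^*\Phi=\sum_m\big(-X_{\phi_m}F_m+\beta\cJ(\phi_m)F_m\big),\qquad
\cJ(\phi)=2\int\phi'\,\Im(\bar\psi\psi').
\end{equation}
Here $\cJ(\phi)$ is the limit in $L^2(\mu)$ of the same expression evaluated at $\Pi_L\psi$, as $L\to\infty$.

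\subsection{What is meant by a solution}\label{subsect:solution}

The following definition adapts the energy solutions of Gon\c{c}alves and Jara \cite{GoJ} and Gubinelli and Jara \cite{GuJ}. A \emph{solution of the free equation} consists of a cylindrical Wiener process $W$ on $L^2(\T;\mathbb R)$ and a process $\psi$, continuous in $(t,x)$ and adapted to the underlying filtration, such that for some $C$:
\begin{itemize}
\item[(S1)] the law of $\psi(t)$ is at most $C\mu$ for all $t\ge0$;
\item[(S2)] $\E\big|\int_{t_0}^{t_0+t}X^*\Phi\,dt'\big|^2\le Ct\int\|\Phi\|^2d\mu$ for all simple $\Phi$ and all $t_0,t\ge0$;
\item[(S3)] for all $F\in\cP$,
\[
F(\psi(t))-F(\psi(0))=\int_0^tAF\,dt'-\kappa\lim_{K\to\infty}\int_0^tX^*\Pi_KXF\,dt'+\gamma\int_0^t(XF,dW).
\]
\end{itemize}
The limit exists in mean square by (S2).

To recognize the equation, apply (S3) to $F=\int\phi|\Pi_L\psi|^2$ and let $L\to\infty$. Since $XF\to0$ and $AF\to\cJ(\phi)$, we get $d\int\phi|\psi|^2=\cJ(\phi)\,dt$. Also, for any $F\in\cP$,
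\[
-\kappa X^*\Pi_KXF=\sum_{|m|\le K}\big(\kappa X_{\phi_m}^2F-\lambda\cJ(\phi_m)X_{\phi_m}F\big),
\]
where the first term is the Stratonovich correction. So (S3) is the chain rule for
\[
i\,d\psi+\psi_{xx}\,dt+\lim_{K\to\infty}\psi\circ\Pi_K\big(\gamma\,dW-\lambda\,d|\psi|^2\big)=0 .
\]
The Stratonovich correction diverges in proportion to $K$. The damping term cancels this divergence, and no counterterm is added.

The focusing term in \eqref{eq:spde} amounts to a shift of $\dot W$. Solutions of \eqref{eq:spde} are accordingly defined as Girsanov transforms of free solutions. The details are in Section~\ref{subsect:focus}.

\subsection{Previous results on noise and thermalization}

The well-posedness theory for stochastic NLS begun by de Bouard and Debussche \cite{dBD} needs spatially correlated noise. So does the additive heat bath of Carlen, Fr\"ohlich and Lebowitz \cite{CFL}. For the undamped linear equation with mollified white noise, Gu \cite{Gu} showed that the average wave function converges after renormalization. Heating of the undamped lattice to infinite temperature is studied in \cite{EDJ}.

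The closest work is \cite{HO}. It proves exponential convergence to the Gibbs measure at fixed $l$. In the cubic case it also proves concentration near the soliton when first $t\to\infty$, and then $l\to0$ with $\beta l\to\infty$. It does not take a continuum limit of the dynamics.

Uniqueness of energy solutions through the generator was developed by Gubinelli and Perkowski \cite{GP} and by Gr\"afner, Perkowski and Popat \cite{GPP}. The reduction to a resolvent equation used below follows that approach. Their equations are semilinear with additive noise, so the symmetric part of the generator is an Ornstein--Uhlenbeck operator. Equation \eqref{eq:spde} is quasilinear. Its noise does not act on $|\psi|$, and it vanishes altogether at zeros of $\psi$. The next section deals with these differences.

\section{Analytical methods: a hypoelliptic estimate for the resolvent equation}\label{sect:methods}

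In this section $\E$ is integration against $\mu$, and $\|\cdot\|_\mu$ is the root mean square of the relevant Hilbert norm (Hilbert--Schmidt for second derivatives). Rescaling $\psi$ changes neither $A$ nor $X$, so we take $2\beta=1$.

\begin{proposition}\label{prop}
Let $a>0$, let $u\in L^\infty(\mu)$ and let $G$ be a field. Suppose that
\begin{equation}\label{eq:weak}
\E[uX^*\Phi]=\E(G,\Phi),\qquad \E[uAF]=a\,\E[uF]+\kappa\,\E(G,XF)
\end{equation}
for all simple $\Phi$ and all $F\in\cP$. Then $u=0$.
\end{proposition}

Formally one takes $F=u$. To justify this we smooth $u$ by an operator $T$ that commutes with $A$, and show that $XTu$ stays bounded. Lemma~\ref{lem:comm} bounds the commutator of $X$ and $T$ by the full gradient, in the spirit of \cite{DL,AF}. Lemma~\ref{lem:block} recovers the full gradient from the equation. It combines a mixed term, of the kind used in hypocoercivity \cite{Vil}, with a Morawetz multiplier.

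Implicit constants may depend on $a,\kappa,u,G$, but never on the parameters $\eps$ and $K$ below.

\subsection{Smoothing}

Write $\psi=\pi^{-1/2}\sum_k\jb{k}^{-1}z_ke^{ikx}$, with $z_k$ independent standard complex Gaussians. Let $\partial_k=\partial/\partial z_k$ and $\bar\partial_k=\partial/\partial\bar z_k$. These are independent annihilation operators on complex $L^2(\mu)$, with $z_k=\partial_k^*+\bar\partial_k$ and $\bar z_k=\bar\partial_k^*+\partial_k$. Fix
\[
\alpha=0.95,\qquad s=1-\alpha/2=0.525,\qquad q_k=\jb{k}^\alpha .
\]
Then $q_{j+k}\le q_j+q_k$ and $\sum_kq_k\jb{k}^{-2}=\sum_k\jb{k}^{-2s}<\infty$. For $\eps>0$ set
\[
\cL=D^*\Lambda^{-2s}D=\sum_kq_k(\partial_k^*\partial_k+\bar\partial_k^*\bar\partial_k),\qquad
T=T_\eps=e^{-\eps\cL},\qquad \cL_\eps=1+\eps\cL .
\]
On fields, put $\hat T=e^{-\eps\Lambda^\alpha}T$.

The operators $A$, $\cL$ and $D^*D$ are diagonal in the basis of complex Hermite polynomials. The operator $A$ is skew, and
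\begin{equation}\label{eq:crude}
|A|\le D^*D=\sum_k\jb{k}^2(\partial_k^*\partial_k+\bar\partial_k^*\bar\partial_k)\le\cL^{2/\alpha}.
\end{equation}
Let $e$ range over the real orthonormal basis $e^{ikx}/\sqrt{2\pi}$, $ie^{ikx}/\sqrt{2\pi}$. The derivative $D_e$ in the direction $e$ has adjoint $D_e^*=-D_e+(\Lambda^2e,\psi)$.

The operator $T$ maps $L^2(\mu)$ into $\cS=\bigcap_j\operatorname{Dom}\cL^j$, in which $\cP$ is dense. The space $\cS$ is preserved by $A$, $D_e$, $D_e^*$ and $X_{\phi_m}$, and by multiplication by $C_b^\infty$ functions of finitely many coordinates. The maps $D$ and $X$ are continuous from $\cS$ to $L^2$. Hence \eqref{eq:weak}, and the rules of calculus used below, extend from $\cP$ to $\cS$.

\subsection{The commutator}

\begin{lemma}\label{lem:comm}
The operator $\cR=XT-\hat TX$ satisfies
\[
\|\cL_\eps^{1/2}\cR F\|_\mu^2\lesssim\eps\,\|D\cL_\eps^{-3/2}F\|_\mu^2,\qquad F\in\cP .
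\]
\end{lemma}

\begin{proof}
The Fourier components $X_m=\int e^{imx}X\,dx$ are
\[
X_m=i\sum_{k-j=m}\Big[\frac{\jb{k}}{\jb{j}}\partial_j^*\partial_k-\frac{\jb{j}}{\jb{k}}\bar\partial_k^*\bar\partial_j+c_{jk}\,\bar\partial_j\partial_k\Big],
\qquad c_{jk}=\frac{k^2-j^2}{\jb{j}\jb{k}} .
\]
Put $t_j=\eps q_j$. The components of $\cR$ are then $X_mT-e^{-t_m}TX_m$. We use $\partial_kT=e^{-t_k}T\partial_k$ and its analogues. By subadditivity, both $t_m+t_j-t_k$ and $t_j+t_k-t_m$ lie in $[0,2t_j]$. For $t$ in that interval, $1-e^{-t}\le3t_j/(1+t_j)$.

The first term of $X_m$ contributes
\[
i\sum_j\frac{\jb{k}}{\jb{j}}\big(1-e^{-(t_m+t_j-t_k)}\big)\partial_j^*\partial_kTF .
\]
For any functions $f_j$, the commutation relations give
\[
\Big\|\sum_j\partial_j^*f_j\Big\|_\mu^2
\le\sum_j\|f_j\|_\mu^2+\sum_{j,j'}\frac{q_{j'}}{q_j}\|\partial_{j'}f_j\|_\mu^2
\le\sum_j\frac{1+t_j}{t_j}\|\cL_\eps^{1/2}f_j\|_\mu^2 .
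\]
Also $\cL_\eps^{1/2}\partial_j^*=\partial_j^*(\cL_\eps+t_j)^{1/2}$, and $\cL_\eps+t_j\le(1+t_j)\cL_\eps$. After summing over $m$, the weighted squared norm of this contribution is therefore at most
\[
9\sum_j\frac{t_j}{\jb{j}^2}\sum_k\jb{k}^2\|\cL_\eps\partial_kTF\|_\mu^2\lesssim\eps\|D\cL_\eps^{-3/2}F\|_\mu^2 .
\]
The second term of $X_m$ is treated in the same way, with $j$ and $k$ exchanged.

The third term contributes $i\sum_jc_{jk}(e^{-t_j-t_k}-e^{-t_m})T\bar\partial_j\partial_kF$. By symmetry it suffices to consider $|j|\le|k|$. There $|c_{jk}|\le2|m|/\jb{j}$ and $\jb{m}\le2\jb{k}$. With $y=\cL_\eps^{-2}F$,
\[
\|\cL_\eps^{1/2}T\bar\partial_j\partial_kF\|_\mu
=\|\cL_\eps^{1/2}T(\cL_\eps+t_j+t_k)^2\bar\partial_j\partial_ky\|_\mu
\lesssim(1+t_k)^2\|\bar\partial_j\partial_ky\|_\mu .
\]
Cauchy--Schwarz in $j$, with the summable weight $q_j\jb{j}^{-2}$, now bounds the weighted squared norm by a constant times
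\[
\eps\sum_{|j|\le|k|}t_j\Big[\frac{|m|e^{-t_m}(1+t_k)^2}{1+t_j}\Big]^2\|\bar\partial_j\partial_ky\|_\mu^2 .
\]
We have $1+t_k\le(1+t_j)(1+t_m)$ and $|m|(1+t_k)\le2\jb{k}(1+t_m)$, so the bracket is $O(\jb{k})$. Finally $\sum_jt_j\bar\partial_j^*\bar\partial_j\le\cL_\eps$, which leaves the bound $\eps\|D\cL_\eps^{1/2}y\|_\mu^2$.
\end{proof}

By \eqref{eq:crude} and $2/\alpha<3$, the operator $\cR$ and its estimate extend to all of $L^2(\mu)$. The identity $\E(XTF,\Phi)=\E[FX^*\hat T\Phi]+\E(\cR F,\Phi)$ also extends to $F\in L^2(\mu)$ for each simple $\Phi$. With the first part of \eqref{eq:weak}, it gives $XTu=\hat TG+\cR u$.

From now on let
\[
v=Tu,\qquad w=Dv,\qquad Q(\eps)=\eps\|w\|_\mu^2,\qquad \cQ=\cQ(\eps)=1+\eps\|D\cL_\eps^{-3/2}u\|_\mu^2 .
\]
The spectral theorem and Lemma~\ref{lem:comm} give
\begin{gather}
\eps\|w\|_\mu^2+\eps^2\|\Lambda^{\alpha/2}w\|_\mu^2+\eps^2\|\Lambda^{-s}Dw\|_\mu^2=\eps\|D\cL_\eps^{1/2}v\|_\mu^2\lesssim\cQ,\label{eq:B1}\\
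\|\cL_\eps^{1/2}\hat TG\|_\mu^2\lesssim1,\qquad \|\cL_\eps^{1/2}Xv\|_\mu^2\lesssim\cQ .\label{eq:B2}
\end{gather}
Differentiating Mehler's formula for $Tu$, and using $e^{-t}(1-e^{-2t})^{-1/2}\le(2t)^{-1/2}$, gives the pointwise bound
\begin{equation}\label{eq:B3}
\eps\|\Lambda^{-s}w\|^2\le\|u\|_\infty^2\qquad\mu\text{-almost surely}.
\end{equation}

\subsection{Recovering the full gradient from dispersion}

Fix a smooth, real, even $\chi_0$, supported in $1/2\le|\xi|\le4$ and equal to $1$ on $1\le|\xi|\le2$. Let $P=P_K$ be the Fourier multiplier $\chi_0(k/K)$. Put $\theta=10^{-3}$.

\begin{lemma}\label{lem:block}
There is $K_0$ such that $\eps\|P_Kw\|_\mu^2\lesssim K^{-\theta}\cQ(\eps)$ for all $K\ge K_0$ and all $\eps>0$.
\end{lemma}

\begin{proof}
If $\eps K^\alpha\ge K^\theta$, this follows from the second term of \eqref{eq:B1}. So assume $\eps\le K^{\theta-\alpha}$, and set
\[
\eta=K^{-0.1},\qquad M=\eta K=K^{0.9},\qquad\omega=K^{-1/2+2\theta}.
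\]
Then
\begin{equation}\label{eq:small}
\eps M\le K^{-0.05+\theta},\qquad M\omega^2=K^{-0.1+4\theta}.
\end{equation}
Write $f=Pw$, and let $g=\partial_x^{-1}f$ be its antiderivative of mean zero.

\emph{Step 1: a good event.}
Let $\Theta=1+\|\psi\|_{C^{1/2-\theta}}$. Let $\cG$ be the event that $\Theta\le K^\theta$ and that $\{x:|\psi(x)|\le4\eta\}$ has length at most $\eta$. We claim that $\mu(\cG^c)$ decays faster than any power of $K$.

For the condition on $\Theta$ this follows from its moments. For the other, take $x_1<\dots<x_\ell$ in an arc of length $\pi$, and let $d_j=x_j-x_{j-1}$. Given the earlier values, $\psi(x_j)$ is a complex Gaussian of variance $\gtrsim d_j$. This holds because the tent function of half-width $d_j$ centered at $x_j$ vanishes at the earlier points and has squared Cameron--Martin norm $O(1/d_j)$. So the conditional probability of $|\psi(x_j)|\le4\eta$ is
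\[
\lesssim\min(1,\eta^2/d_j)\le\eta^{3/2}d_j^{-3/4}.
\]
Integrating over the $x_j$, the $\ell$-th moment of the length is at most $C_\ell\eta^{3\ell/2}$. Markov's inequality proves the claim.

By \eqref{eq:B3}, $\eps\|f\|^2\lesssim K^{2s}$ pointwise. Hence, for each fixed $\ell$,
\begin{equation}\label{eq:bad}
\eps\,\E\big[K^\ell\Theta^\ell\|f\|^2;\cG^c\big]\lesssim K^{-1}.
\end{equation}

Let $\varphi$ and $\varphi_1$ be smooth Fourier truncations of $\psi$ at frequencies $K$ and $\sqrt K$. On $\cG$, uniformly in $x$,
\begin{equation}\label{eq:phi}
\begin{gathered}
|\varphi|\lesssim K^\theta,\qquad|\psi-\varphi|\lesssim\omega,\qquad|\varphi'|\lesssim K\omega,\qquad|\varphi''|\lesssim K^2\omega,\\
|\psi-\varphi_1|\le\eta,\qquad|\varphi_1'|\lesssim K^{1/4+2\theta},\qquad|\varphi_1''|\lesssim K^{3/4+2\theta}.
\end{gathered}
\end{equation}
Let $\tilde P$ be any multiplier $\tilde\chi(k/K)$ with $\tilde\chi$ in a bounded subset of $C_c^\infty$. Its kernel is concentrated at scale $1/K$, so on $\cG$
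\begin{equation}\label{eq:Pcomm}
\|[\tilde P,\psi]\|_{L^2\to L^2}+\|[\tilde P,\varphi]\|_{L^2\to L^2}\lesssim\omega .
\end{equation}
Define
\[
Y^2=\|f\|^2+MK^{-2\theta}\|\varphi f\|^2 .
\]
Since $g$ has the form $K^{-1}\tilde Pf$ and $\omega\le M^{-1/2}$, we have on $\cG$
\begin{equation}\label{eq:Y}
\|\varphi f\|+\omega\|f\|+K\big(\|\varphi g\|+\omega\|g\|\big)\lesssim M^{-1/2}K^\theta Y .
\end{equation}

\emph{Step 2: the test function.}
Choose a smooth $\chi:\mathbb C\to[0,1]$ equal to $1$ on $|z|\le2$ and to $0$ on $|z|\ge3$. Let $r=\chi(\varphi_1/\eta)$, let $r_0$ be its mean over $\T$, and set
\[
h=\frac{\varphi^2}{1+|\varphi|^2},\qquad p(x)=\frac{\eta}{\eta+r_0}\int_0^x(r-r_0).
\]
For every $\psi$ we have $|h|\le1$, $|p'|\le1$ and $|p|\le2\pi\eta$. Under any variation of $\psi$, the variations of $p$ and $r$ satisfy
\begin{equation}\label{eq:varp}
\|\delta p\|_\infty\lesssim\|\delta r\|_{L^1}\lesssim\eta^{-1}\|\delta\varphi_1\|_{L^1}.
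\end{equation}
Define a symmetric, real-linear, finite rank operator $b=b(\psi)$ by the quadratic form
\[
(w,bw)=\int p\,\Im(\bar gg')-M\Im\int\bar hg^2 .
\]
The second term will transfer control from the phase to the amplitude. The first will cover the set where $\psi$ is small. Explicitly,
\begin{equation}\label{eq:V}
V:=bw=\tfrac i2P\partial_x^{-1}(pf)+\tfrac i2P(pg)+iMP\partial_x^{-1}(h\bar g).
\end{equation}
We will use $F=D^*V=\sum_eD_e^*V_e$, where $V_e=(V,e)$. This is a finite sum, and $F\in\cS$.

We have $DAv=Aw-iw''$ and $\E[A(w,bw)]=0$. Therefore
\begin{equation}\label{eq:Xi}
\E[uATF]=-\E(DAv,V)=\E\,\Xi,\qquad \Xi=(iw'',bw)+\tfrac12(w,(Ab)w).
\end{equation}

\emph{Step 3: lower bound for $\Xi$.}
Along the flow $g_t=ig''$,
\[
\partial_t\Im(\bar gg')=\big(\tfrac12(|g|^2)''-2|g'|^2\big)',\qquad \partial_t(g^2)=i\big((g^2)''-2(g')^2\big).
\]
It follows that
\begin{align*}
\Xi={}&\int\big(p'|f|^2+M\Re(\bar hf^2)\big)-\int\big(\tfrac14p'''|g|^2+\tfrac M2\Re(\bar h''g^2)\big)\\
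&+\tfrac12\int\big((Ap)\Im(\bar gf)-M\Im(\overline{Ah}\,g^2)\big).
\end{align*}
For the first integral, use the identity
\[
\Re(\bar hf^2)=\frac{|\varphi|^2|f|^2-2(i\varphi\cdot f)^2}{1+|\varphi|^2}.
\]
On $\cG$ we have $r_0\le\eta$. Where $|\psi|\le\eta$, we have $r=1$ and so $p'\ge1/4$. Elsewhere $p'\ge-1$, while $M|\varphi|^2/(1+|\varphi|^2)\gtrsim M\eta^2=K^{0.7}$. For large $K$ the first integral is thus at least $cY^2-2M\|i\varphi\cdot f\|^2$, with $c>0$ fixed.

The other two integrals are $o(Y^2)$ on $\cG$. Indeed $A\varphi=i\varphi''$ and $A\varphi_1=i\varphi_1''$. By \eqref{eq:phi} and \eqref{eq:varp}, $|p'''|+|Ap|\lesssim K^{0.86}$, so the terms containing $p$ are $O(K^{-0.14}\|f\|^2)$. Next, $|h''|+|Ah|\lesssim|\varphi||\varphi''|+|\varphi'|^2$. By \eqref{eq:Y} and \eqref{eq:small}, the terms containing $h$ are
\[
\lesssim MK^2\omega\big(\|\varphi g\|+\omega\|g\|\big)\|g\|\lesssim M^{1/2}\omega K^\theta Y^2=K^{-0.05+3\theta}Y^2 .
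\]
Since $Xv=i\psi\cdot w$, \eqref{eq:phi} and \eqref{eq:Pcomm} give $\|i\varphi\cdot f\|\lesssim\|Xv\|+\omega\|w\|$. So on $\cG$,
\[
\tfrac c2Y^2\le\Xi+CM\|Xv\|^2+CM\omega^2\|w\|^2 .
\]
Off $\cG$, both $Y^2$ and $|\Xi|$ are covered by \eqref{eq:bad}. Using \eqref{eq:B1}, \eqref{eq:B2} and \eqref{eq:small}, we obtain
\begin{equation}\label{eq:lower}
\eps\,\E Y^2\lesssim\eps|\E\,\Xi|+K^{-0.04}\cQ .
\end{equation}

\emph{Step 4: bounds for $V$.}
For every $\psi$, \eqref{eq:V} gives
\[
\|\Lambda^sb\Lambda^s\|_{L^2\to L^2}\lesssim MK^{2s-2}=K^{-0.05},\qquad\|\Lambda^2V\|\lesssim M\|f\| .
\]
At each $x$ we have $\sum_e|D_eh|^2\lesssim K$, and $\sum_e|D_ep|^2\lesssim\eta^{-2}$ by \eqref{eq:varp}. Hence
\[
\Big(\sum_e\|\Lambda^s(D_eb)w\|^2\Big)^{1/2}\lesssim K^s\big(K^{-1}\eta^{-1}+MK^{-3/2}\big)\|f\|\lesssim K^{-0.05}\|f\| .
\]
With \eqref{eq:B1} and \eqref{eq:small}, these bounds imply
\begin{equation}\label{eq:V1}
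\eps\|\Lambda^sDV\|_\mu+\eps^{3/2}\|\Lambda^2V\|_\mu\lesssim K^{-0.04}\cQ^{1/2}.
\end{equation}

Next, $X_\phi w=DX_\phi v+i\phi w$, so
\[
X_\phi V=(X_\phi b)w+b\,DX_\phi v+b(i\phi w).
\]
The map $\phi\mapsto i\phi\psi$ has norm at most $\Theta$. Also $\sum_m\|\Lambda^{-s}(\phi_mw)\|^2\lesssim\|w\|^2$, because $s>1/2$. Thus
\[
\sum_m\|\Lambda^sX_{\phi_m}V\|_\mu^2\lesssim K^{-0.1}\big(\|\Theta f\|_\mu^2+\|\cL^{1/2}Xv\|_\mu^2+\|w\|_\mu^2\big).
\]
By \eqref{eq:B1}, \eqref{eq:B2} and \eqref{eq:bad}, it follows that
\begin{equation}\label{eq:V2}
\eps\sum_m\|\Lambda^sX_{\phi_m}V\|_\mu^2\lesssim K^{-0.08}\cQ .
\end{equation}

Finally, apply $\psi\Lambda^2$ to \eqref{eq:V}, and move $\psi$ through the multipliers by \eqref{eq:Pcomm}. Since $\eta K=M$, this bounds $\|\psi\Lambda^2V\|$ on $\cG$ by $CM$ times the left side of \eqref{eq:Y}. That is, $\|\psi\Lambda^2V\|\lesssim M^{1/2}K^\theta Y$. By \eqref{eq:small} and \eqref{eq:bad},
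\begin{equation}\label{eq:V3}
\eps\|\psi\Lambda^2V\|_\mu\lesssim K^{-0.02}(\eps\,\E Y^2)^{1/2}+K^{-1/2}.
\end{equation}

\emph{Step 5: upper bound for $\E\,\Xi$.}
Test \eqref{eq:weak} with $TF$ and use \eqref{eq:Xi}:
\begin{equation}\label{eq:tested}
\E\,\Xi=a\,\E(w,bw)+\kappa\,\E(G,\cR F)+\kappa\,\E(\hat TG,XF).
\end{equation}
For the first term, $\eps|\E(w,bw)|\lesssim K^{-1}\cQ$.

For the second, $D_eF=(\Lambda^2V,e)+D^*D_eV$. The operator $\cL_\eps^{-1/2}D^*\Lambda^{-s}$ has norm at most $\eps^{-1/2}$, by the definition of $\cL$. So Lemma~\ref{lem:comm} gives
\[
\eps\|\cR F\|_\mu\lesssim\eps^{3/2}\|\cL_\eps^{-1/2}DF\|_\mu\le\eps^{3/2}\|\Lambda^2V\|_\mu+\eps\|\Lambda^sDV\|_\mu .
\]

For the third, the relation $[X_\phi,D_e^*]=D_{i\phi e}+(\Lambda^2e,i\phi\psi)$ gives
\[
X_\phi F=D^*X_\phi V+\Big(\phi,\ i\psi\cdot\Lambda^2V+\sum_e ie\cdot DV_e\Big).
\]
Here $\|\sum_eie\cdot DV_e\|\lesssim\sum_e\|DV_e\|\lesssim\|\Lambda^sDV\|$, again because $s>1/2$. Moving $D^*$ onto $\hat TG$ and using \eqref{eq:B2},
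\[
\eps|\E(\hat TG,XF)|\lesssim\Big(\eps\sum_m\|\Lambda^sX_{\phi_m}V\|_\mu^2\Big)^{1/2}+\eps\|\psi\Lambda^2V\|_\mu+\eps\|\Lambda^sDV\|_\mu .
\]

Insert these bounds and \eqref{eq:V1}--\eqref{eq:V3} into \eqref{eq:tested}, and then into \eqref{eq:lower}. Since $\cQ\ge1$, we find
\[
\eps\,\E Y^2\lesssim K^{-0.02}(\eps\,\E Y^2)^{1/2}+K^{-0.04}\cQ .
\]
The left side is finite by \eqref{eq:B3}. Hence $\eps\|f\|_\mu^2\le\eps\,\E Y^2\lesssim K^{-0.04}\cQ$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop}}

Sum Lemma~\ref{lem:block} over dyadic $K\ge K_1$, and use \eqref{eq:B3} for the lower frequencies. For every dyadic $K_1\ge K_0$ and every $\eps>0$,
\begin{equation}\label{eq:closing}
Q(\eps)\le CK_1^{2s}+CK_1^{-\theta}\cQ(\eps).
\end{equation}
The formula $\cL_\eps^{-3}=\frac12\int_0^\infty t^2e^{-t}T_{\eps t}\,dt$ shows that
\[
\cQ(\eps)=1+\int_0^\infty te^{-t}Q(\eps t/2)\,dt .
\]
By \eqref{eq:crude}, $Q(\eps)\lesssim\eps^{-\varrho}$ with $\varrho=2/\alpha-1<2$. In particular $\int_0^\infty t^{1-\varrho}e^{-t}dt$ is finite. We can therefore fix $K_1$ and $C_1$ so that, by \eqref{eq:closing}, any bound $Q(\eps)\le a_0+b_0\eps^{-\varrho}$ valid for all $\eps$ implies
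\[
Q(\eps)\le C_1+\tfrac12\big(a_0+b_0\eps^{-\varrho}\big)\quad\text{for all }\eps .
\]
Iteration gives $Q\le2C_1$, so $\cQ$ is bounded as well.

By \eqref{eq:B2}, $XT_\eps u$ is then bounded as $\eps\to0$. Testing against simple fields shows that it converges weakly to $G$. Take $F=T_\eps u$ in \eqref{eq:weak}. The left side equals $\E[T_{\eps/2}u\;AT_{\eps/2}u]=0$. In the limit we get $a\|u\|_\mu^2+\kappa\|G\|_\mu^2=0$, so $u=0$. \qed

\section{Results on the continuum limit}\label{sect:results}

\subsection{Noise without damping: the limit is zero}

\begin{theorem}\label{thm:undamped}
Let $\lambda=0$, let $\N(\Psi(0))\le N_1$ for all $l$, and let $\zeta:\T\to\mathbb C$ be smooth.
\begin{itemize}
\item[(a)] If $\sigma=1$, then for arbitrary such initial data, $\E(\zeta,\Psi(t))_l^2\le C(e^{-\gamma^2t/l}+l)$ for all $t\ge0$.
\item[(b)] For any $\sigma$, if $\Psi(0)$ has a Lebesgue density bounded by $\exp(o(l^{-2}))$, then for each $t$, $\int_0^t(\zeta,\Psi)_l\,dt'\to0$ in probability as $l\to0$.
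\end{itemize}
\end{theorem}

Since $\N$ is conserved, all of it is lost to rapid oscillation. Part (b) covers any fixed continuous profile with independent uniform errors of size $l^j$ at the nodes, however large the fixed power $j$.

\begin{proof}
Let $F=(\zeta,\Psi)_l$. Since $\beta=0$, we have $X_l^*X_lF=F/l$. Also $\|X_lF\|_l^2\le\|\zeta\|_\infty^2N_1$.

For (a), $dF=(-\kappa F/l+A_lF)\,dt+d\mathfrak m$. Summation by parts and $|\Psi_n|^2\le N_1/l$ give $|A_lF|\le Cl^{-1/2}$. Variation of constants and It\^o's isometry give the claim.

For (b), first start from the uniform law on the ball $\N\le N_1$, which is invariant. By \eqref{eq:sum}, $\int_0^tF\,dt'=l(\mathfrak m_t+\hat{\mathfrak m}_t)/(2\kappa)$. Both martingales have bounded quadratic variation. So this integral exceeds $\delta$ in modulus with probability at most $4\exp(-c\delta^2/(tl^2))$. The ball has volume $\exp(o(l^{-2}))$ at most, so the given initial law multiplies this probability by at most $\exp(o(l^{-2}))$.
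\end{proof}

\subsection{Noise with damping: existence, uniqueness and convergence}

Now let $\lambda>0$. Call a random function $\psi_0$ \emph{admissible} if it is independent of the noise and its law has a bounded density with respect to $\mu$. For example, $\mu$ may be conditioned on an arbitrarily small uniform neighborhood of any continuous profile. The lattice data are the samples $\Psi_n(0)=\psi_0(x_n)$. The convergence statements below extend to every law absolutely continuous with respect to $\mu$, by approximation in total variation.

\begin{theorem}\label{thm:free}
Let $\lambda,\gamma>0$ and let $\psi_0$ be admissible. The free equation has a solution with the initial law of $\psi_0$, and the law of this solution is unique. The free lattice solutions $\psi^l$ converge to it in law, uniformly on compact subsets of $[0,\infty)\times\T$.

The solution is a Markov process, conserves $\N$ and leaves $\mu$ invariant. It is locally H\"older continuous of every order below $1/4$ in $t$ and below $1/2$ in $x$.
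\end{theorem}

\begin{proof}
\emph{Uniqueness.}
Take a solution, a time $t_0$, a number $a>0$ and a bounded random variable $Z$ measurable at time $t_0$. Define $u_0$ and $u$ by
\[
\int u_0F\,d\mu=\E[ZF(\psi(t_0))],\qquad \int uF\,d\mu=\int_0^\infty e^{-at}\,\E[ZF(\psi(t_0+t))]\,dt .
\]
Both are bounded, by (S1). For simple $\Phi$,
\[
\int uX^*\Phi\,d\mu=a\int_0^\infty e^{-at}\,\E\Big[Z\int_{t_0}^{t_0+t}X^*\Phi\,dt'\Big]dt .
\]
By (S2) this is a bounded functional of $\Phi$, so it equals $\int(G,\Phi)\,d\mu$ for some field $G$. Multiply (S3), taken between $t_0$ and $t_0+t$, by $Zae^{-at}$. Taking expectations and integrating in $t$ gives
\[
\int uAF\,d\mu=\int\big(auF+\kappa(G,XF)-u_0F\big)\,d\mu .
\]
By Proposition~\ref{prop}, $u_0$ determines $u$, independently of the solution and of $Z$. Inverting the Laplace transform, $u_0$ determines $\E[ZF(\psi(t_0+t))]$ for every $t$ and every bounded continuous $F$.

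Taking for $Z$ a product of functions of $\psi$ at earlier times, we determine all finite-dimensional distributions by induction. Replacing $Z$ by $Z-\E[Z\mid\psi(t_0)]$, for which $u_0=0$, gives the Markov property.

\emph{The initial data.}
The minimum of $\int_0^l(|\psi'|^2+|\psi|^2)$ with end values $z,z'$ is
\[
|z-z'|^2/\sinh l+\big(|z|^2+|z'|^2\big)\tanh(l/2).
\]
So the samples of a $\mu$-distributed function are Gaussian, with Fourier variances $1+O(l^2)$ times those of $\mu_l$. Their relative entropy with respect to $\mu_l$ is $O(l^3)$. Consequently the interpolated $\mu_l$ converge weakly to $\mu$ on $C(\T)$. Also, after a change that vanishes in total variation, we may assume that the law of $\Psi(0)$ is at most $C\mu_l$. Bounds for the stationary process then apply, up to the factor $C$.

\emph{Tightness.}
We claim that for the stationary process, all $p<\infty$ and $|t-t'|\le1$,
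\begin{equation}\label{eq:holder}
\|\psi^l(t,x)-\psi^l(t',x')\|_{L^p}\le C_p\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big).
\end{equation}
The spatial bound is a Gaussian estimate under $\mu_l$. For a time increment $t$, let $\delta=\max(\sqrt t,l)$. Let $\zeta$ be $1$ or $i$ times a lattice tent function centered at $x_n$, of half-width $\delta$ and unit integral. For $F=(\zeta,\Psi)_l$, in every $L^p(\mu_l)$,
\[
A_lF=O(\|\nabla_l\zeta\|_l)=O(\delta^{-3/2}),\qquad \|X_lF\|_l=O(\delta^{-1/2}).
\]
By \eqref{eq:diff} and the Burkholder--Davis--Gundy inequality, the increment of $F$ is $O(t\delta^{-3/2}+t^{1/2}\delta^{-1/2})=O(t^{1/4})$. If $\delta=l$, then $F$ is the real or imaginary part of $\Psi_n$. Otherwise it differs from that part by $O(\delta^{1/2})=O(t^{1/4})$. This proves \eqref{eq:holder}. Kolmogorov's criterion gives tightness, and the H\"older regularity of every limit.

\emph{Identification of limits.}
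Realize $W_n$ as the average of $W$ over $[x_n,x_{n+1})$, and take a limit point $(\psi,W)$ of $(\psi^l,W)$. Then $W$ is a Wiener process for the joint filtration, (S1) holds, and $\N$ is conserved.

Evaluate polynomials on the discrete Fourier coefficients $\hat\Psi_j$, with indices modulo $2\pi/l$. For small $l$, formula \eqref{eq:adjoint} then holds on the lattice, with $\cJ(\phi)$ replaced by $\cJ_l(\phi)=(\phi,X_l\Ham)_l$. This vanishes for constant $\phi$. Extended linearly to $\phi=e^{imx}$ with $m\ne0$, it equals
\[
2\pi i\sum_j(\Omega_{j+m}-\Omega_j)\hat\Psi_j\overline{\hat\Psi_{j+m}},\qquad\Omega_j=4l^{-2}\sin^2(jl/2).
\]
The terms are orthogonal in $L^2(\mu_l)$, with mean squares at most $C_m\jb{j}^{-2}$ for $|j|\le\pi/l$. So $\cJ_l(\phi)$ is approximated, uniformly in $l$, by finite sums that converge to the corresponding partial sums of $\cJ(\phi)$. For simple $\Phi$, the time integrals of $X_l^*\Phi$ therefore converge to those of $X^*\Phi$, jointly with $(\psi^l,W)$. Now \eqref{eq:KV} and Fatou's lemma give (S2).

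In It\^o's formula for $F(\Psi(t))$, replace $X_lF$ by $\Pi_KX_lF$ in both the drift and the martingale. By \eqref{eq:KV}, the error has mean square at most
\[
Ct\int\|(1-\Pi_K)X_lF\|_l^2\,d\mu_l\ \longrightarrow\ Ct\int\|(1-\Pi_K)XF\|^2d\mu\qquad(l\to0).
\]
For fixed $K$ all remaining terms converge. The drift was just treated, and the martingale is a finite sum of stochastic integrals with uniformly convergent integrands. Letting $K\to\infty$ gives (S3).

Every limit point is thus a solution. By uniqueness the whole family converges, and the invariance of $\mu$ follows from that of $\mu_l$.
\end{proof}

\subsection{Adding self-focusing}\label{subsect:focus}

Let $\tau_R$ be the first time at which the supremum norm of a path is at least $R$. Let $N_c=\sqrt3\,\pi/2$ be the energy of the Townes soliton of the quintic equation on the line.

\begin{theorem}\label{thm:focus}
Let $\lambda,\gamma>0$, let $\psi_0$ be admissible, and let $\psi^l$ interpolate the solution of \eqref{eq:lattice}.
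\begin{itemize}
\item[(a)] For every $\sigma$, equation \eqref{eq:spde} has a solution up to the collapse time $\tau_\infty=\lim_{R\to\infty}\tau_R>0$. It is unique in law and conserves $\N$. For all but countably many $R$, the process $\psi^l$ stopped at $\tau_R$ converges in law, locally uniformly, to $\psi$ stopped at $\tau_R$.
\item[(b)] Suppose that $\sigma=1$, or that $\sigma=2$ and $\N(\psi_0)<N_c$ almost surely. Then $\tau_\infty=\infty$ almost surely, and $\psi^l$ converges to $\psi$ in law, uniformly on compact subsets of $[0,\infty)\times\T$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Choose a smooth $U_R$ with $U_R(0)=0$, such that $U_R'$ has compact support, $0\le U_R'(\rho)\le\rho^\sigma$, and $U_R'(\rho)=\rho^\sigma$ for $\rho\le R^2$. Given a free solution, change the measure up to time $t$ by the density
\begin{equation}\label{eq:girsanov}
\exp\Big(\frac1\gamma\int_0^t\big(U_R'(|\psi|^2),dW\big)-\frac1{2\gamma^2}\int_0^t\|U_R'(|\psi|^2)\|^2dt'\Big).
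\end{equation}
By Girsanov's theorem, (S3) then holds with a new Wiener process and the additional drift $(XF,U_R'(|\psi|^2))$, the limit in $K$ being in probability. Up to $\tau_R$, this is \eqref{eq:spde}. The densities for $R$ and for $R'>R$ agree up to $\tau_R$, so they define one process up to $\tau_\infty$. This is the meaning of a solution of \eqref{eq:spde}.

The density \eqref{eq:girsanov} is a functional of the path $\psi$ alone, and it is the same functional for every free solution. Indeed, (S3) expresses $\int_0^t(i\psi\cdot\zeta,dW)$ in terms of the path, for each trigonometric polynomial $\zeta$. Moreover $U_R'(|\psi|^2)=i\psi\cdot\zeta_*$, where $\zeta_*=i\psi\,U_R'(|\psi|^2)/|\psi|^2$ is bounded and continuous. It can be approximated by step processes, adapted to $\psi$, whose values are trigonometric polynomials. Uniqueness in law therefore follows from Theorem~\ref{thm:free}.

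The lattice equation with potential $U_R$ is obtained from the free one by the lattice version of \eqref{eq:girsanov}. These densities are bounded in $L^2$, uniformly in $l$, because $U_R'$ is bounded. They converge in law to \eqref{eq:girsanov}, jointly with the free $\psi^l$. So the lattice solutions with potential $U_R$ converge in law. They agree with the solutions of \eqref{eq:lattice} up to $\tau_R$. Finally, stopping at a given level is almost surely continuous at the limit for all but countably many levels. Letting $R$ run through the integers proves (a).

(b) By conditioning we may assume $\N(\psi_0)\le N_0<N_1$, with $N_1<N_c$ if $\sigma=2$. We need the following bound, which goes back to Lebowitz, Rose and Speer \cite{LRS} (see also \cite{OST}): for some $p_0>1$,
\begin{equation}\label{eq:LRS}
\int_{\N\le N_1}\exp\Big(\frac{p_0\beta}{\sigma+1}\int|\psi|^{2\sigma+2}\Big)d\mu<\infty .
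\end{equation}

Here is a proof in our normalization. For $\delta>0$, let $d(\psi)=\inf\{\|\Lambda y\|:\|\psi-y\|_\infty\le\delta\}$. The ball $\|\psi\|_\infty\le\delta$ has positive measure. The Gaussian isoperimetric inequality therefore gives $\int e^{\beta'd^2}d\mu<\infty$ for every $\beta'<\beta$. The sharp Gagliardo--Nirenberg inequality on the circle \cite{LRS,OST} reads
\[
\tfrac13\int|y|^6\le(N_c^{-2}+\delta)\|y\|^4\|y'\|^2+C_\delta\|y\|^6 .
\]
On $\N\le N_1$ it implies $\frac13\int|\psi|^6\le\big((N_1/N_c)^2+o(1)\big)d^2+C_\delta'$, where $o(1)$ refers to $\delta\to0$. This proves \eqref{eq:LRS} for $\sigma=2$. For $\sigma=1$, use in addition $|\psi|^4\le\delta|\psi|^6+C_\delta$.

The lattice equation with potential $U_R$ preserves the probability measure
\[
\nu_{l,R}\propto\mathbf 1_{\N\le N_1}\exp\Big(\beta l\sum_nU_R(|\Psi_n|^2)\Big)\mu_l .
\]
Fix $R$ and let $l\to0$. Since $U_R$ is bounded, weak convergence of $\mu_l$ and \eqref{eq:LRS} show that, for small $l$,
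\[
\Big\|\frac{d\nu_{l,R}}{d\mu_l}\Big\|_{L^{p_0}(\mu_l)}\le C,\qquad \mathbf 1_{\N\le N_1}\,\mu_l\le C\nu_{l,R},
\]
with $C$ independent of $R$.

By H\"older's inequality, the proof of \eqref{eq:holder} now applies under $\nu_{l,R}$, with constants independent of $R$. The only new term in $A_lF$ is $(\zeta,iU_R'\Psi)_l$. It is $O(1)$ in every $L^p$, since $U_R'(\rho)\le\rho^\sigma$. Kolmogorov's criterion thus bounds the expected supremum of $|\psi^l|$ on $[0,t]\times\T$, independently of $R$.

Up to an error that vanishes in total variation, the initial law is at most $C\nu_{l,R}$. Hence
\[
\limsup_{l\to0}\mathbb P\big(\tau_R(\psi^l)\le t\big)\le C_t/R .
\]
Together with (a), this gives $\tau_\infty=\infty$ and convergence without stopping.
\end{proof}

\section{Conclusions and Plans}

For spatially uncorrelated noise on the circle, and the classes of data specified above, the following has been proved.
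\begin{itemize}
\item Without damping, the continuum limit is zero.
\item Any positive damping gives a unique continuum limit, which is continuous and retains all of the energy $\N$.
\item The damping cancels the divergent Stratonovich correction, so no renormalization is needed.
\item There is no collapse for the cubic equation, or for the quintic equation below the Townes threshold, at any temperature.
\end{itemize}

Several questions are not settled here.
\begin{itemize}
\item Convergence with damping from a prescribed smooth initial function. Admissible data can be uniformly close to such a function, but have thermal roughness at small scales.
\item Pathwise uniqueness, and uniqueness without conditions (S1) and (S2).
\item Whether $\tau_\infty$ is finite for the quintic equation when $\N>N_c$, and the thresholds for collapse observed in \cite{LW}.
\item The damped two-dimensional model, for which $\mu$ is carried by distributions.
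\end{itemize}

\end{document}
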